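# ALMOST CALIBRATED CYCLES: EXISTENCE AND APPROXIMATION

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

Closed positive currents are plentiful in calibrated geometry, while calibrated cycles are very hard to find. We show that this gap disappears when the tangent planes are allowed an arbitrarily small tilt. For a bundle of distinguished planes with connected fibres, every strictly positive closed current is a limit of normalized integral cycles whose tangent planes are uniformly as close to the distinguished ones as one wishes. A rational homology class is kept exactly. There is one topological hypothesis, which always holds in the Kähler, associative, coassociative and Cayley cases.

It follows that the Hodge conjecture, and the Hodge Question of Harvey and Lawson for these calibrations, hold up to an arbitrarily small pointwise angle. For curves, and for associative and special Lagrangian 3-folds, the cycles can be made smooth. In particular, every compact $G_2$-manifold contains closed embedded 3-manifolds which are almost associative at every point.

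## TABLE OF CONTENTS

1. Introduction.
2. The Classical Geometries and the Lifting Condition.
3. Lifting a Current to the Bundle of Planes.
4. A Deformation Theorem for a Field of Planes.
5. The Approximation Theorem.
6. Smoothing in Dimensions Two and Three.
7. Applications.

## 1. Introduction.

The purpose of this paper is to produce cycles from positivity in calibrated geometry. Our starting point is the work of Harvey and Lawson on tangents to subsolutions [HL₃], [HL₄]. In complex analysis the set where a plurisubharmonic function has density at least $c>0$ is an analytic subvariety [Siu]. Harvey and Lawson studied the same sets in the potential theory attached to a family $\mathbb G$ of $p$-planes. They found them to be discrete in special Lagrangian, associative, coassociative and Cayley geometry ([HL₃, Thm. 14.1] together with [HL₄]). Thus the singularities of subsolutions do not supply calibrated varieties.

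The underlying problem remains. A form of it is their Hodge Question with positivity [HL₂, §6]:

*If an integral homology class contains a strictly positive closed current, does a multiple of the class contain a calibrated integral cycle?*

For the Kähler calibrations on projective manifolds, an affirmative answer would imply the Hodge conjecture. We prove that the answer is affirmative if "calibrated" is replaced by "within angle $\varepsilon$ of calibrated at every point", for any $\varepsilon>0$.

Throughout, $X$ is a closed Riemannian $n$-manifold, and oriented $p$-planes are identified with unit simple $p$-vectors. We fix a set $\mathbb G$ of oriented tangent $p$-planes with two properties.

(i) (Smoothness) $\pi:\mathbb G\to X$ is a smooth subbundle of the oriented Grassmann bundle, whose fibres are closed manifolds.

(ii) (Connectedness) The fibres of $\pi$ are connected.

Write $\xi(y)$ for the $p$-vector given by $y\in\mathbb G$. A finite measure $\mu\ge0$ on $\mathbb G$ defines a current on $X$ by
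$$T(\beta)=\int_{\mathbb G}\beta(\xi)\,d\mu. \tag{1.1}$$
Such currents are called **positive**. We call $T$ **strictly positive** if $\mu$ can be chosen to dominate a smooth, everywhere positive measure. A homology class **lifts** if it lies in the image of $\pi_*:H_p(\mathbb G;\mathbf R)\to H_p(X;\mathbf R)$.

A plane is **$\varepsilon$-close** to $\xi$ if it is the graph, with the induced orientation, of a linear map $\xi\to\xi^\perp$ of norm at most $\varepsilon$. Let $K$ be a finite simplicial complex and $F:K\to X$ a continuous map which is smooth on each simplex. An **$\varepsilon$-cycle** is the image of a simplicial $p$-cycle $\sum w_\sigma\sigma$ with all $w_\sigma>0$, such that $F$ immerses each $\sigma$ and every tangent plane is $\varepsilon$-close to a plane of $\mathbb G$. It is **integral** if the $w_\sigma$ are integers. Limits of currents are taken in the flat norm.

**THEOREM 1.1. (Approximation by Cycles).** *Let $T$ be a closed strictly positive current whose class lifts, and let $\varepsilon>0$. Then*
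$$T=\lim_{j\to\infty} \frac1{k_j}Z_j$$
*for integral $\varepsilon$-cycles $Z_j$ and positive integers $k_j$. If $[T]$ is the real image of $c\in H_p(X;\mathbf Z)$, one can arrange that $[Z_j]=k_jc$.*

No integrability is assumed, and $\mathbb G$ need not come from a calibration. Connectedness cannot be dropped (Example 5.2). For complex planes we obtain a geometric characterization of Hodge classes.

**THEOREM 1.2. (The Hodge Conjecture up to an Angle).** *Let $X$ be a projective manifold of complex dimension $m$, with an integral Kähler form $\omega$. Let $\mathbb G$ be the bundle of complex $k$-planes, and let $\mathfrak h$ be the Poincaré dual of $[\omega]^{m-k}$. A class $c\in H_{2k}(X;\mathbf Q)$ is a Hodge class if and only if there is an integer $N$ with the following property: for every $\varepsilon>0$, some positive multiple of $c+N\mathfrak h$ contains an integral $\varepsilon$-cycle.*

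The essential point is that $N$ does not depend on $\varepsilon$. The Hodge conjecture is the same assertion with holomorphic cycles in place of $\varepsilon$-cycles.

By a **classical calibration** we mean a parallel Kähler, special Lagrangian, associative, coassociative or Cayley calibration $\phi$ [HL₁]. In these cases $\mathbb G$ is the bundle of $\phi$-planes.

**THEOREM 1.3. (The Hodge Question up to an Angle).** *Let $\phi$ be a classical calibration on $X$.*

*(a) For every $\varepsilon>0$ there are non-zero integral $\varepsilon$-cycles in $X$.*

*For (b) and (c) assume, in the special Lagrangian case, that $\dim_{\mathbf C}X\le5$.*

*(b) If an integral class contains a closed strictly positive current, then for every $\varepsilon>0$ a positive multiple of it contains an integral $\varepsilon$-cycle.*

*(c) A closed current is positive if and only if it is a limit of currents $Z_j/k_j$, where $Z_j$ is an integral $\varepsilon_j$-cycle, $k_j$ is a positive integer and $\varepsilon_j\to0$.*

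Parts (a) and (c) are false with $\varepsilon=0$. A generic complex torus has no proper subvarieties of positive dimension. Babaee and Huh [BH] showed that approximation by effective algebraic cycles can fail even on a projective toric variety.

In low dimensions the singularities of the cycles can be removed.

**THEOREM 1.4. (Smooth Representatives).** *Suppose $\mathbb G$ consists of the complex lines of an orthogonal almost complex structure with $n\ge4$, the special Lagrangian planes of an $SU(3)$-structure, or the associative planes of a $G_2$-structure. Then the cycles in Theorem 1.1 can be taken to be smooth closed immersed submanifolds. They can be taken embedded when $n>2p$.*

**THEOREM 1.5. (Associative Submanifolds).** *Let $\varphi$ be a torsion-free $G_2$-structure on a closed 7-manifold $X$, and let $\varepsilon>0$. There is a non-empty closed embedded 3-manifold $L\subset X$ whose tangent planes are all $\varepsilon$-close to associative planes. Moreover, $L$ can be chosen to be exactly associative for a closed $G_2$-structure $\varphi'$ with $[\varphi']=[\varphi]$ and $|\varphi'-\varphi|\le\varepsilon$.*

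*If the holonomy is $G_2$, there is an open cone in $H_3(X;\mathbf R)$, independent of $\varepsilon$, in which every integral class has a positive multiple represented by such an $L$.*

We should be clear about what is not proved. The multiplicities depend on $\varepsilon$, and we obtain no exactly calibrated cycles for the original structure. We do not resolve the singularities when $p\ge4$. In the special Lagrangian case the cycles are not claimed to be exactly Lagrangian.

The proof of Theorem 1.1 has two steps. A positive current mixes many planes at each point. In the first step we separate them by lifting $T$ to a *closed* current on the total space $\mathbb G$. After the fibres are shrunk, the lift is nearly tangent to a single field of planes. In the second step we replace it by a simplicial cycle, giving each simplex the flux through the dual Voronoi face. That face is perpendicular to the simplex, so the flux has the right sign on *every* simplex.

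### The Work of Donaldson, and of Burago and Ivanov

The closest predecessor is Donaldson's theorem [D]. On a closed symplectic manifold with integral $[\omega]$, the class dual to $k[\omega]$ contains an embedded submanifold within angle $O(k^{-1/2})$ of being complex. Auroux [Au] and Muñoz, Presas and Sols [MPS] extended this to zero sets and degeneracy loci of twisted bundles. In those results the direction of the homology class tends to a power of $[\omega]$ as the angle tends to zero. Here the direction of the class is fixed, and no line bundle or complex structure is needed. On the other hand, we recover neither Donaldson's rate nor embeddedness in codimension two. Symplectic surfaces in more general classes were constructed by Li [Li], without small-angle control.

An averaged version of Theorem 1.3(b) is classical. By Federer's comparison of real and integral minimizers [F], there are integral cycles in the class $kc$ whose mass exceeds their $\phi$-integral by $o(k)$. This gives no pointwise information. Burago and Ivanov [BI] constructed polyhedral cycles in Euclidean space with an approximately prescribed distribution of tangent planes, allowing uncontrolled faces of small total area. De Rosa, Lei and Young [DLY] made this explicit, and obtained fillings all of whose faces project positively to a fixed plane. In Theorem 1.1 there are no uncontrolled faces, the cone of allowed planes is arbitrarily narrow, and the manifold is curved.

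### Sources of the Method

Positive currents for a field of cones were introduced by Sullivan [Su], and for calibrations by Harvey and Lawson [HL₁]. Lemma 3.1 is de Rham's regularization. Section 4 is modelled on the deformation theorem of Federer and Fleming [FF] and on Whitney's elementary forms [W]. Lemma 4.2 is a version of Thurston's jiggling [T]. The perpendicularity of Voronoi and Delaunay faces is classical, and its use to obtain positive weights is familiar from discrete Hodge theory. Section 6 uses the Lüroth–Clebsch theorem in the manner of Berstein and Edmonds [BE].

## 2. The Classical Geometries and the Lifting Condition.

In this section we check the hypotheses of Theorem 1.1 for the classical calibrations. The fibres of $\mathbb G$ are the following simply connected homogeneous spaces [HL₁].

| Geometry | Fibre |
|---|---|
| Kähler | $U(m)/(U(k)\times U(m-k))$ |
| Associative, coassociative | $G_2/SO(4)$ |
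| Cayley | $Spin(7)/(Sp(1)^3/\pm1)$ |
| Special Lagrangian | $SU(m)/SO(m)$ |

The invariant probability measures on the fibres, together with the volume of $X$, define by (1.1) a strictly positive current $T_0$. It is given by a parallel $p$-vector field, so it is closed. By invariance this field is a positive multiple of the metric dual of $\phi$.

**Lemma 2.1.** *If $\gamma$ is a smooth $p$-vector field with values in the linear span of $\mathbb G$, then $\gamma+NT_0$ is strictly positive for all large $N$.*

**Proof.** On a fibre, the map $\ell\mapsto\int\ell\,\xi$ takes the restrictions of linear functions onto the span of $\mathbb G$. It has an invariant right inverse. Hence $\gamma$ is given by (1.1) for a signed measure with bounded density. ∎

**Lemma 2.2.** *Every class lifts in the Kähler, associative, coassociative and Cayley cases, and in the special Lagrangian case when $m\le5$. The class of $T_0$ lifts in all cases.*

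**Proof.** Every class lifts if and only if $\pi^*$ is injective on $H^p(X;\mathbf R)$. In the first three rows of the table the isotropy group has maximal rank, so the Euler characteristic $\chi$ of the fibre is positive. If $e$ is the Euler class of the vertical bundle, the fibre integral of $e\cup\pi^*\beta$ is $\chi\beta$. Thus $\pi^*$ is injective.

For $m\le5$ the real cohomology of $SU(m)/SO(m)$ vanishes in degrees $1,\dots,m-1$. The Serre spectral sequence then gives injectivity in degree $p=m$.

For general $m$, suppose a closed $m$-form $\beta$ becomes exact on $\mathbb G$. Then it becomes exact on the $SU(m)$ frame bundle. By Chevalley's theorem [GHV, Ch. IX], the cohomology of that bundle is computed by the complex $\Omega^*(X)\otimes\Lambda(x_2,\dots,x_m)$, where $dx_j=c_j$ is the $j$-th Chern form. Hence $\beta=d\gamma_0+\sum c_j\wedge\gamma_j$ for some forms $\gamma_j$. The current $T_0$ is given by a form of type $(m,0)+(0,m)$, whose product with each $c_j$ is zero. Therefore $T_0(\beta)=0$, and $[T_0]$ lifts. ∎

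## 3. Lifting a Current to the Bundle of Planes.

We return to a general $\mathbb G$, and write $Y$ for its total space. Choose a splitting $TY=\mathcal H\oplus\mathcal V$ with $\mathcal V=\ker d\pi$. Choose a metric $g$ on $Y$ for which the splitting is orthogonal and $d\pi$ is isometric on $\mathcal H$. Let $dy$ be its Riemannian measure. We identify $\Lambda_p\mathcal H$ with $\pi^*\Lambda_pTX$. In this way $\xi$ becomes a smooth field of oriented $p$-planes on $Y$.

A smooth current on $Y$ is a $p$-vector field times $dy$. Its **horizontal part** is the component of this field in $\Lambda_p\mathcal H$. Its push-forward to $X$ is obtained by integrating the horizontal part over the fibres.

**Lemma 3.1. (Regularization).** *Let $T$ be closed and strictly positive, and let $\delta>0$. There are a smooth function $f>0$ on $Y$ and a smooth section $a$ of $\Lambda_p\mathcal H$ such that*
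$$|a-f\xi|\le\delta f, \tag{3.1}$$
*and such that $T'=\pi_*(a\,dy)$ is closed, homologous to $T$, and within $\delta$ of $T$ in the flat norm.*

**Proof.** Choose finitely many vector fields which span $TY$ everywhere, each either vertical or the horizontal lift of a vector field on $X$. Let $\Psi_s$ be the composition of their flows for times $s=(s_1,\dots,s_l)$. It covers a diffeomorphism $\psi_s$ of $X$. For small $s$ the maps $s\mapsto\Psi_s(y)$ are submersions.

Let $\rho$ be a smooth probability density supported near $s=0$, and let $\mu$ be as in the definition of strict positivity. Put
$$\xi_s(\Psi_sy)=(d\psi_s)_*\xi(y)$$
and define
$$f\,dy=\int (\Psi_s)_*\mu\;\rho(s)\,ds,\qquad a\,dy=\int \xi_s\,(\Psi_s)_*\mu\;\rho(s)\,ds.$$
The submersion property makes $f$ and $a$ smooth, and strict positivity gives $f>0$. If the support of $\rho$ is small, then $|\xi_s-\xi|\le\delta$ there, which gives (3.1). Finally,
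$$T'=\int(\psi_s)_*T\,\rho(s)\,ds.$$
The remaining assertions follow from the homotopy formula, after shrinking the support of $\rho$ if necessary. ∎

The current $a\,dy$ is usually not closed. The next result closes it without changing its horizontal part. This is the only place where connectedness and the lifting condition are used.

**Proposition 3.2. (The Closed Lift).** *Let $a$ be a smooth section of $\Lambda_p\mathcal H$. Suppose $T'=\pi_*(a\,dy)$ is closed and its class lifts. Then there is a smooth closed current $S$ on $Y$ with horizontal part $a$.*

**Proof.** Choose a smooth closed current $S_1$ on $Y$ with $T'-\pi_*S_1=\partial B$, where $B$ is smooth. The horizontal lift of $B$, divided by the volume of the fibres, is a smooth current $\widetilde B$ with $\pi_*\widetilde B=B$. After adding $\partial\widetilde B$ to $S_1$ we have $\pi_*S_1=T'$.

Let $b$ be $a$ minus the horizontal part of $S_1$. On the fibre over $x$, this is a function with values in the fixed vector space $\Lambda_pT_xX$, and its integral is zero. The fibre is closed and connected. Hence there is a unique solution $u$ of mean zero to the fibrewise Poisson equation
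$$\operatorname{div}_{\mathcal V}\nabla_{\mathcal V}u=b,$$
and $u$ is smooth on $Y$.

Write $u=\sum u_Ie_I$ in a local frame of $\Lambda_pTX$, and set
$$R=\Big(\sum_I\nabla_{\mathcal V}u_I\wedge e_I\Big)\,dy.$$
This $(p+1)$-current does not depend on the frame. Each of its terms has one vertical factor, so it annihilates forms $\psi\,\pi^*\gamma$. For a function $\psi$ on $Y$ and a $p$-form $\beta$ on $X$ we therefore have
$$\partial R(\psi\,\pi^*\beta)=R(d\psi\wedge\pi^*\beta)=\int\big\langle\nabla_{\mathcal V}\psi,\nabla_{\mathcal V}(\beta(u))\big\rangle\,dy=-\int\psi\,\beta(b)\,dy.$$
Thus $\partial R$ has horizontal part $-b$. Take $S=S_1-\partial R$. ∎

## 4. A Deformation Theorem for a Field of Planes.

This section concerns a single field of planes on an arbitrary closed manifold. It is important that the constant below does not depend on the metric.

**THEOREM 4.1. (Directed Deformation).** *For each $d$ there is a constant $c_0\in(0,1)$ with the following property. Let $Y$ be a closed Riemannian $d$-manifold with a smooth field $\xi$ of oriented $p$-planes. Let $S=\vec S\,\nu$ be a closed $p$-current, where $\nu\ge0$ is a finite measure and*
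$$|\vec S-\xi|\le c_0\qquad\nu\text{-almost everywhere}.$$
*Then $S$ is a limit of homologous simplicial cycles with positive real coefficients, made of smoothly immersed simplices whose unit tangent $p$-vectors $\tau$ satisfy $\langle\tau,\xi\rangle\ge c_0$ everywhere.*

By Nash's theorem [N] we may assume that $Y$ is isometrically embedded in some $\mathbf R^M$. We work at a small scale $h$. Terms written $O(\cdot)$ may depend on the embedding and on $\xi$. For an ordered set $\sigma=(v_0,\dots,v_k)$ of points, put
$$E_\sigma=(v_1-v_0)\wedge\dots\wedge(v_k-v_0).$$

**Lemma 4.2. (Jiggling).** *There is $c_1=c_1(d)\in(0,1)$ such that, for all small $h$, there is a finite set $V\subset Y$ with these properties.*

*(a) Distinct points of $V$ are at least $h$ apart, and every point of $Y$ is within $4h$ of $V$.*

*(b) If $\sigma\subset V$ has $p+1$ elements and diameter at most $10h$, then $\sigma$ can be oriented so that*
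$$\langle E_\sigma,\xi(z)\rangle\ge c_1h^p\quad\text{for all }z\in Y\text{ within }20h\text{ of }\sigma.$$

**Proof.** Take a maximal $3h$-separated set $z_1,z_2,\dots$ in $Y$. We choose $v_i\in Y\cap B(z_i,h)$ one after another. Any such choice satisfies (a).

Let $P_i$ be orthogonal projection onto the plane $\xi(z_i)$. Consider all non-empty sets of at most $p$ earlier points lying in $B(z_i,20h)$. For small $h$ their number is bounded in terms of $d$. The image of each under $P_i$ spans a proper affine subspace of the $p$-plane. The points of $Y\cap B(z_i,h)$ which project to within $ch$ of a given such subspace make up a fraction at most $C(d)c$ of its volume. So for a suitable $c=c(d)>0$ we can choose $v_i$ with $P_iv_i$ at distance at least $ch$ from all these subspaces.

List the points of $\sigma$ in the order in which they were chosen. The projections attached to them differ by $O(h)$. By induction on $k$, the projected parallelepiped spanned by the first $k+1$ points has $k$-volume at least $(ch)^k-O(h^{k+1})$. Since $\xi$ varies by $O(h)$ near $\sigma$, the case $k=p$ gives (b). ∎

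### Smoothed Voronoi Faces

Fix a smooth non-decreasing function $H$ on $\mathbf R$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For $v\in V$ put $t_v(z)=-|z-v|^2/h^2$. For distinct points $\sigma=(v_0,\dots,v_k)$ of $V$ define
$$g_\sigma=\int_{\mathbf R}\ \prod_{v\in\sigma}H'(s-t_v)\prod_{w\in V\setminus\sigma}H(s-t_w)\,ds\ \ge 0$$
and
$$\eta_\sigma=g_\sigma\;d(t_{v_1}-t_{v_0})\wedge\dots\wedge d(t_{v_k}-t_{v_0}).$$
The $k$-form $\eta_\sigma$ is alternating in the vertices. It is a smoothing of the Voronoi face dual to $\sigma$. The differences $t_v-t_w$ are affine functions, so for every $k$-vector $\zeta$,
$$\eta_\sigma(\zeta)=(2/h^2)^k\,g_\sigma\,\langle E_\sigma,\zeta\rangle. \tag{4.1}$$

**Lemma 4.3.** *These forms have the following properties.*

*(a) $\sum_v\eta_v=1$.*

*(b) $d\eta_{(v_0,\dots,v_k)}=\sum_{w}\eta_{(w,v_0,\dots,v_k)}$, where $w$ runs over the other points of $V$.*

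*(c) If $z\in Y$ and $g_\sigma(z)\ne0$, then every vertex of $\sigma$ is within $5h$ of $z$. In particular $|\eta_\sigma|=O(h^{-k})$ on $Y$.*

**Proof.** The sum in (a) is the integral of the $s$-derivative of $\prod_wH(s-t_w)$, which is $1$.

For (b), substitute $s+t_{v_0}$ for $s$. This expresses $g_\sigma$ as a function of the differences $t_{v_0}-t_w$. The derivatives corresponding to $w\in\sigma$ disappear in the wedge product. For $w\notin\sigma$ the derivative is $g_{(w,\sigma)}$, and
$$d(t_{v_0}-t_w)\wedge\bigwedge_{i=1}^kd(t_{v_i}-t_{v_0})=\bigwedge_{i=0}^kd(t_{v_i}-t_w).$$

For (c), a non-zero integrand forces $t_v(z)>t_w(z)-2$ for all $v\in\sigma$ and $w\in V$. By Lemma 4.2(a), some $t_w(z)$ is at least $-16$. Hence $|z-v|^2<18h^2$. Since $g_\sigma\le(\max H')^k$, the bound on $\eta_\sigma$ follows from (4.1). ∎

**Proof of Theorem 4.1.** Put $c_0=\frac12c_110^{-d}$. Let $K$ be the abstract complex of subsets of $V$ of diameter at most $10h$. Write $[\sigma]$ for the affine simplex in $\mathbf R^M$ with vertices $\sigma$. Orient the $p$-simplices as in Lemma 4.2(b), and set
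$$w_\sigma=S(\eta_\sigma),\qquad Z=\sum_{\dim\sigma=p}w_\sigma[\sigma].$$

*The weights are non-negative.* We have $|E_\sigma|\le(10h)^p$. Hence, $\nu$-almost everywhere on the set where $g_\sigma\ne0$,
$$\langle E_\sigma,\vec S\rangle\ge c_1h^p-c_0(10h)^p>0.$$
By (4.1), $w_\sigma\ge0$. We discard the simplices of weight zero.

*The chain is a cycle.* By Lemma 4.3(b), the coefficient of a $(p-1)$-simplex $\sigma'$ in the simplicial boundary of $\sum w_\sigma\sigma$ is $S(d\eta_{\sigma'})$. This is zero because $S$ is closed.

*The cycle is close to $S$.* Write $(S\llcorner\eta)(\alpha)=S(\eta\wedge\alpha)$. On $\mathbf R^M\times\mathbf R^M$ consider the $p$-current
$$\mathcal S=\sum_{k=0}^p\ \sum_{\dim\sigma=k}[\sigma]\times(S\llcorner\eta_\sigma).$$
For a $k$-form $\eta$ with $k<p$ we have $\partial(S\llcorner\eta)=(-1)^{k+1}S\llcorner d\eta$. Hence
$$\partial\mathcal S=\sum_{1\le\dim\sigma\le p}\partial[\sigma]\times(S\llcorner\eta_\sigma)\ -\sum_{0\le\dim\sigma<p}[\sigma]\times(S\llcorner d\eta_\sigma).$$
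The two sums cancel by Lemma 4.3(b), so $\mathcal S$ is closed.

Under the first projection only the terms with $k=p$ survive, and the image of $\mathcal S$ is $Z$. Under the second only those with $k=0$ survive, and the image is $S$ by Lemma 4.3(a). Each point of $Y$ lies in boundedly many of the supports of the $\eta_\sigma$. Since $[\sigma]$ has mass $O(h^k)$ and $|\eta_\sigma|=O(h^{-k})$, the mass of $\mathcal S$ is bounded independently of $h$.

The two projections differ by at most $5h$ on the support of $\mathcal S$. The linear homotopy between them gives
$$Z-S=\partial R,\qquad \mathbf M(R)=O(h),$$
with $R$ supported within $5h$ of $Y$.

*Return to $Y$.* Let $\varpi$ be the nearest-point retraction onto $Y$. Then $\varpi_*Z$ is homologous to $S$ in $Y$, and tends to $S$ as $h\to0$. The unit tangent of $[\sigma]$ has inner product at least $2c_0$ with $\xi(v_0)$. On $[\sigma]$, the differential of $\varpi$ is within $O(h)$ of orthogonal projection onto $T_{v_0}Y$. That projection does not increase norms and does not change the inner product with $\xi(v_0)$. So for small $h$ the map $\varpi$ immerses $[\sigma]$, with $\langle\tau,\xi\rangle\ge c_0$. ∎

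## 5. The Approximation Theorem.

We now combine the last two sections by a change of metric on $Y=\mathbb G$.

**Proof of Theorem 1.1.** Assume $\varepsilon<1$. Let $c_0$ be the constant of Theorem 4.1 for $d=\dim Y$. Set $\kappa=c_0\varepsilon$, and take any
$$0<\delta\le\tfrac12c_0\kappa^p.$$
Apply Lemma 3.1 and then Proposition 3.2. We obtain a smooth closed current $S$ on $Y$ with $\pi_*S=T'$. It has the form
$$S=(\xi+e+e')\,f\,dy,$$
where $e$ is horizontal with $|e|\le\delta$, and each term of $e'$ has a vertical factor. Since $f>0$ and $Y$ is compact, $|e'|\le A$ for some finite $A$.

Let $\mathcal N$ be the orthogonal complement of the plane $\xi$ in $\mathcal H$, so that
$$TY=\xi\oplus\mathcal N\oplus\mathcal V.$$
Define a metric $g'$ by multiplying lengths in these three summands by $1$, $\kappa^{-1}$ and $\lambda$ respectively, where $0<\lambda\le1$. Then
$$|e|_{g'}\le\delta\kappa^{-p}\le\tfrac12c_0,\qquad |e'|_{g'}\le A\kappa^{-p}\lambda.$$
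Choose $\lambda$ so that the last quantity is at most $\frac12c_0$.

Theorem 4.1 now applies to $(Y,g')$. It approximates $S$ by homologous cycles $\widetilde Z$ with positive real coefficients. A tangent plane $\tau$ of $\widetilde Z$ satisfies $\langle\tau,\xi\rangle_{g'}\ge c_0$. It is therefore the positively oriented graph of a linear map
$$\xi\longrightarrow\mathcal N\oplus\mathcal V$$
of $g'$-norm at most $1/c_0$. In the original metric, the $\mathcal N$-component of this map has norm at most $\kappa/c_0=\varepsilon$. Hence $d\pi$ is injective on $\tau$, and
$$d\pi(\tau)\ \text{ is }\varepsilon\text{-close to }\xi(y)\ \text{ at each point }y\text{ of }\widetilde Z. \tag{5.1}$$
Thus $\pi_*\widetilde Z$ is an $\varepsilon$-cycle with real weights, homologous to $T$. By taking $\delta$ and then $h$ small, we bring it as close to $T$ as we wish.

It remains to make the weights rational. Fix the finitely many simplices which occur. The cycle condition is a system of linear equations with integer coefficients. Its rational solutions are dense among its real ones, and positivity of the weights is an open condition. If $[T]$ is rational, we add the rational linear equations which prescribe the class in $H_p(X;\mathbf R)$, and the same argument applies. Clear denominators. A further multiplication by the order of the torsion subgroup of $H_p(X;\mathbf Z)$ gives $[Z_j]=k_jc$. ∎

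**Remark 5.1.** The proof also controls the distribution of tangent planes. Test $\widetilde Z\to S$ against $\psi\,\xi^\flat$, where $\psi$ is a function on $Y$ and $\xi^\flat$ is the horizontal form $g$-dual to $\xi$. The measures $f\,dy$ tend to $\mu$ as the support of $\rho$ shrinks. Together with (3.1) and (5.1), this shows that the oriented varifolds of the normalized cycles can be made to converge to $\mu$ as $\varepsilon\to0$.

**Example 5.2. (Connectedness is Needed).** On a flat complex 2-torus, let $\mathbb G$ consist of four constant complex lines $\xi_1,\dots,\xi_4$ which form a basis of the real $(1,1)$-vectors. For a function $u$ which is small in $C^2$, the current
$$T=\sum\xi_i+dd^cu=\sum f_i\xi_i$$
is closed and strictly positive. Choose $u$ so that $f_1$ is not constant along $\xi_1$.

The planes $\xi_i$ are pairwise transverse. For small $\varepsilon$, the four parts of an $\varepsilon$-cycle therefore have mutually singular boundaries, so each part is closed. If $T$ were a limit of normalized $\varepsilon_j$-cycles with $\varepsilon_j\to0$, then $f_1\xi_1$ would be closed. It is not.

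## 6. Smoothing in Dimensions Two and Three.

Here we prove Theorem 1.4. The cycles constructed above are locally branched coverings of nearly flat discs. We first make the branching standard, and then resolve it using complex curves. In this section $\varepsilon$ is small, and $C$ denotes constants depending only on $n$.

Start with an integral cycle from Section 5. Take $w_\sigma$ copies of each simplex. Pair off the $(p-1)$-faces which lie over the same simplex with opposite induced orientations, and glue each pair. This gives a compact oriented pseudomanifold $Q$ and a map $F:Q\to X$ representing the cycle. If $p=2$, then $Q$ is a surface. If $p=3$, it is a manifold away from its vertices.

The map $F$ factors through $Y$. By (5.1) there is therefore a *continuous* field $\zeta$ of $\mathbb G$-planes along $F$, to which the tangent planes of all simplices are $\varepsilon$-close. When $F$ is moved slightly, we move $\zeta$ with it.

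Call $F$ **flat** at a point if it maps a neighborhood of that point into a smooth $p$-dimensional submanifold. Orient that submanifold by projection to $\zeta$. Then $F$ preserves orientation on every simplex. It is consequently a local homeomorphism across the open $(p-1)$-faces, and has positive local degree at the remaining points. In particular, it is an open map into the submanifold, whose germ is therefore uniquely determined.

**Lemma 6.1. (Flattening).** *After an arbitrarily small change in the uniform and flat norms, $F$ is flat at every point, and its tangent planes are $C\varepsilon$-close to $\zeta$.*

**Proof.** We treat the faces in order of increasing dimension $k=0,\dots,p-1$. Suppose $F$ is flat near the $(k-1)$-skeleton, and let $\tau$ be a $k$-face. Choose a compact disc $\tau'$ in the open face such that $F$ is flat at all points of $\tau$ outside the interior of $\tau'$. For a vertex take $\tau'=\tau$.

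Extend the image of one adjacent $p$-simplex smoothly across $F(\tau')$. Near $\partial\tau'$ choose the extension to agree with the submanifolds which already contain the image of $F$. This is possible by a partition of unity, since those submanifolds extend the same simplex. Call the result $\Sigma$.

Use tubular coordinates $(x,y)$, with $x\in\Sigma$ and $y$ normal to $\Sigma$. Write $F=(x,y)$ near $\tau'$, and let $\varrho$ be the distance from $x$ to $F(\tau)$. On each adjacent simplex, close to $\tau'$, we have $|dy|\le C\varepsilon|dx|$, and $y=0$ on $\tau$. Hence $|y|\le C\varepsilon\varrho$.

Replace $y$ by $\chi(\varrho/r)\,y$, where $\chi$ is a fixed cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For small $r$ the new map is smooth on each simplex and still satisfies $|dy|\le C\varepsilon|dx|$. It is flat along $\tau'$. It is unchanged near $\partial\tau'$, where $y$ was already zero. The changes for different $k$-faces have disjoint supports in $Q$, and tend to zero in both norms as $r\to0$. There are only $p$ stages, so the final constant depends only on $n$. ∎

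Off the $(p-2)$-skeleton, $F$ is now a local homeomorphism onto smooth $p$-manifolds. We give $Q$ the induced smooth structure there, so that $F$ is an immersion. Near a vertex when $p=2$, or near an open edge when $p=3$, the map is a cyclic branched covering. In suitable coordinates it is
$$w\mapsto w^l\qquad\text{or}\qquad(t,w)\mapsto(t,w^l),\qquad w\in\mathbf C.$$

When $p=3$ we must also deal with the vertices. A branched covering of a surface is called *simple* if the monodromy around each branch value is a transposition. We use the theorem of Lüroth and Clebsch (see [BE]):

*Every simple branched covering of $S^2$ by a closed connected oriented surface is equivalent, under orientation-preserving homeomorphisms, to one whose monodromy sequence has the form $s_1,s_1,s_2,s_2,\dots$.*

Such a covering extends over the 3-ball. The branch set of the extension consists of disjoint unknotted arcs joining the paired points, and the meridian of the $i$-th arc has monodromy $s_i$.

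**Lemma 6.2. (Branching along a Link).** *Let $p=3$. Without changing the current, we can replace $Q$ by a closed oriented 3-manifold on which $F$ is an immersion away from a link. Near each component of the link, $F$ is a two-fold covering of a smoothly immersed solid torus, branched along its core. The tangent planes remain $C\varepsilon$-close to $\mathbb G$.*

**Proof.** For each vertex choose a small ball $B$ in the smooth 3-manifold which contains the image of its neighborhood. Take $\partial B$ transverse to the edges and faces. A neighborhood of the vertex is then a branched covering of $B$.

Along each edge, outside smaller balls about its ends, use coordinates $(t,w)$ as above, with the spheres $\partial B$ among the level sets of $t$. Replace $w^l$ by
$$w^l+b\,\chi(|w|)\,w,$$
where $\chi$ is a cutoff equal to $1$ near zero, and $b\ne0$ is small. This splits the edge into $l-1$ curves of two-fold branching. Choose the numbers $b$ for the different edges so that the branch values on each $\partial B$ are distinct.

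The covering of $\partial B$ is now simple. Discard the part of $Q$ inside it. For each component of the covering surface, insert the extension over $B$ described above. Its branch arcs can be chosen smooth, and joined smoothly to the curves arriving along the edges. The branch set has become a union of circles.

Each change took place inside a smooth 3-manifold in $X$ and was fixed on the boundary. It therefore preserved the local degrees, and hence the current. ∎

**Proof of Theorem 1.4.** Suppose first that $p=2$. At a branch point choose coordinates $(z_1,z_2,\dots)$ in which the image disc is the $z_1$-axis, and whose differential at the origin is within $C\varepsilon$ of a unitary map. The covering is $w\mapsto(w^l,0,\dots,0)$. Replace it by
$$w\longmapsto\big(w^l,\ b\,\chi(|w|/r)\,w,\ 0,\dots,0\big),\qquad 0<b\le\varepsilon r^{l-1}, \tag{6.1}$$
where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

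For $|w|\le r$ this is a holomorphic immersion in the chart. For $r\le|w|\le2r$ its slope over the $z_1$-axis is at most $C\varepsilon$. For small $r$, all its tangent planes are therefore $C\varepsilon$-close to complex lines of $X$.

Now let $p=3$, and let $\phi$ be the associative or special Lagrangian form. Consider a branch circle, with unit tangent $\mathbf t$. The 2-form $\mathbf t\lrcorner\phi$ is the Kähler form of an orthogonal complex structure on a subbundle $\mathcal K\subset\mathbf t^\perp$. Its complex rank is $3$ in the associative case and $2$ in the special Lagrangian case. For each complex line $\ell\subset\mathcal K$, the plane $\mathbf t\wedge\ell$ belongs to $\mathbb G$.

The form $\phi$ takes its maximum on $\mathbb G$, so $\phi\ge1-C\varepsilon^2$ on the solid torus. It follows that the normal plane of the core in the solid torus is $C\varepsilon$-close to a complex line subbundle $\ell_1\subset\mathcal K$. Choose a second complex line subbundle $\ell_2\perp\ell_1$. Both are trivial over the circle.

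Take tubular coordinates $(t,z_1,z_2,\dots)$ in which the solid torus is the $(t,z_1)$-space. We can arrange that along the core their differential is within $C\varepsilon$ of an isometry taking the $z_i$-axis complex linearly to $\ell_i$, for $i=1,2$. After twisting the trivialization of $\ell_1$ once, if necessary, the double covering is
$$(t,w)\mapsto(t,w^2,0,\dots).$$
Make the replacement (6.1) with $l=2$, independently of $t$. The result is an immersion. For small $r$ its tangent planes are $C\varepsilon$-close to planes $\mathbf t\wedge\ell\in\mathbb G$.

In both cases we have obtained a smooth closed immersed submanifold. It is homologous to the original cycle and arbitrarily close to it. When $n>2p$, a $C^1$-small perturbation makes it embedded. To finish, start the construction with $\varepsilon/C$ in place of $\varepsilon$. ∎

## 7. Applications.

We now deduce the remaining theorems of the introduction.

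**Proof of Theorem 1.3.** For (a), apply Theorem 1.1 to $T_0\neq0$, whose class lifts by Lemma 2.2. Part (b) follows from Theorem 1.1 and Lemma 2.2.

For (c), let $T$ be closed and positive. Apply Theorem 1.1 to $T+T_0/j$ with $\varepsilon=1/j$, and take a diagonal sequence. Conversely, $\phi\ge\frac12$ on the tangent planes of an $\varepsilon$-cycle when $\varepsilon$ is small. The normalized cycles therefore have bounded volume. A subsequence of their oriented varifolds converges to a measure supported on $\mathbb G$, and this measure represents the limit as in (1.1). ∎

**Proof of Theorem 1.2.** The complex $k$-planes span the real $(k,k)$-vectors, and $[T_0]$ is a positive multiple of $\mathfrak h$. The harmonic representative of a Hodge class $c$ takes values in this span. By Lemma 2.1, the class $c+N\mathfrak h$ contains a closed strictly positive current for some integer $N$. Now apply Theorem 1.3(b) to an integral multiple of this class.

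Conversely, normalize the given cycles to lie in $c+N\mathfrak h$, and let $\varepsilon\to0$. The compactness argument just given produces a closed positive current in that class. It has bidimension $(k,k)$, so $c$ is a Hodge class. ∎

**Proof of Theorem 1.5.** Theorems 1.1 and 1.4, applied to $T_0$, give an embedded $L$. The associative planes span the summand $\Lambda^3_1\oplus\Lambda^3_{27}$. When the holonomy is $G_2$, every harmonic 3-form lies in this summand [J]. By Lemma 2.1, the classes of closed strictly positive currents then contain an open cone about $[T_0]$. This gives the last assertion.

It remains to construct $\varphi'$. Nearest-point projection in the Grassmannian gives a smooth field of associative planes along $L$, within $C\varepsilon$ of $TL$. Choose an automorphism $A$ of $TX|_L$ which carries $TL$ to this field, with $|A-I|\le C\varepsilon$. Rescale $A$ so that $A^*\varphi$ and $\varphi$ have the same restriction to $TL$. The form $\gamma=A^*\varphi-\varphi$ then has norm at most $C\varepsilon$ and vanishes on $TL$.

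In a tubular neighborhood, decompose $\gamma$ by normal degree. Contract each component with the radial vector field, divide by its normal degree, and add the results. This gives a 2-form $\beta$ with $d\beta=\gamma$ at the points of $L$, and with $|\beta|\le C\varepsilon\operatorname{dist}(\cdot,L)$ near $L$. With $\chi$ as in (6.1), set
$$\varphi'=\varphi+d\big(\chi(\operatorname{dist}(\cdot,L)/r)\,\beta\big).$$
For small $r$ we have $|\varphi'-\varphi|\le C\varepsilon$, so $\varphi'$ is a closed $G_2$-structure. Along $L$ it equals $A^*\varphi$, and hence $L$ is associative for it. Again we replace $\varepsilon$ by $\varepsilon/C$ at the outset. ∎

Finally, the duality between positive forms and positive currents [Su] can now be tested on integral cycles. This gives a numerical criterion which applies even on manifolds with no calibrated cycles.

**Corollary 7.1. (A Numerical Criterion).** *Let $\phi$ be as in Theorem 1.3(b). A class $\mathfrak a\in H^p(X;\mathbf R)$ contains a closed form which is positive on every $\phi$-plane if and only if there is $\varepsilon>0$ such that*
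$$\mathfrak a(Z)\ge\varepsilon\operatorname{vol}(Z)\quad\text{for every integral }\varepsilon\text{-cycle }Z.$$

**Proof.** Necessity follows from the compactness of $\mathbb G$. Conversely, $\operatorname{vol}(Z)\ge\phi(Z)$, so Theorem 1.3(c) gives $\mathfrak a(T)\ge\varepsilon\,\phi(T)$ for every closed positive $T$.

Let $\alpha$ represent $\mathfrak a$, and let $\mathcal P$ be the compact convex set of positive currents with $\phi(T)=1$. The set $\mathcal P\cap\{\alpha\le0\}$ contains no closed current. By the Hahn–Banach theorem, some exact form $d\beta$ is positive on it. The image of $\mathcal P$ under $(\alpha,d\beta)$ is thus a compact convex subset of $\mathbf R^2$ which misses the closed negative quadrant. Hence $s\alpha+t\,d\beta>0$ on $\mathcal P$ for some $s,t\ge0$. Testing on $T_0$ shows that $s>0$. The form $\alpha+(t/s)\,d\beta$ has the required property. ∎
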